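\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\RTL}{\R\times\T_L}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\LL}{\mathbb L}

\title{Soliton resolution near line solitary waves of the Zakharov--Kuznetsov equation}
\author{Claude}
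\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the long time behavior of finite energy solutions of the Zakharov--Kuznetsov equation on $\RTL$ which stay close to a line solitary wave. For every $L$ and every speed, including the unstable and the critical ones, such a solution splits into one solitary wave and a sequence of small line solitary waves, with an error tending to zero in $H^1(x>\beta t)$ for every $\beta>0$. The size of the neighborhood does not depend on $\beta$. Earlier results required a speed below or close to the first critical speed, and a neighborhood which shrinks with $\beta$. We also prove the resolution into line solitary waves for all solutions of small mass. The proof combines two Liouville type theorems with a stability estimate for trains of solitons whose speeds may coincide.
\end{abstract}

\section{Introduction}

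The subject of this paper is the Zakharov--Kuznetsov equation on a cylinder,
\begin{equation}\label{ZK}
u_t+\partial_x(\Delta u+u^2)=0,\qquad (t,x,y)\in\R\times\RTL,
\end{equation}
where $\T_L=\R/2\pi L\Z$, $L>0$, and $u$ is real valued. It models ion-acoustic waves in a magnetized plasma \cite{ZK}; see \cite{LLS} for its derivation from the Euler--Poisson system. Molinet and Pilod \cite{MP} showed that \eqref{ZK} is globally well-posed in $H^1(\RTL)$, and by a solution we always mean one of their solutions. The mass and the energy
\[
M(u)=\int_{\RTL}u^2,\qquad E(u)=\int_{\RTL}\Bigl(\frac12|\nabla u|^2-\frac13u^3\Bigr)
\]
are conserved.

A solitary wave is a solution $\Phi(x-ct,y)$ with $c>0$ and $0\ne\Phi\in H^1$. Its profile satisfies
\begin{equation}\label{stat}
-\Delta\Phi+c\Phi-\Phi^2=0,
\end{equation}
that is, $S_c'(\Phi)=0$ for $S_c=E+\frac c2M$. Solutions which do not depend on $y$ solve the Korteweg--de Vries (KdV) equation, and the KdV soliton
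\[
Q_c(x)=\frac{3c}{2}\cosh^{-2}\frac{\sqrt c\,x}{2}
\]
gives the \emph{line solitary wave} of speed $c$.

For the KdV equation, the asymptotic stability of $Q_c$ is due to Pego and Weinstein \cite{PW} in weighted spaces and to Martel and Merle \cite{MM1,MM2} in the energy space. Martel, Merle and Tsai \cite{MMT} treated sums of solitons with distinct speeds. For smooth and rapidly decaying data, Eckhaus and Schuur \cite{ES} obtained the splitting into solitons on the right half line by inverse scattering. C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} carried the method of Martel and Merle over to the localized solitary waves of \eqref{ZK} on $\R^2$.

On the cylinder, Yamazaki \cite{Y1} proved that $Q_{c_0}$ is orbitally stable if and only if $c_0\le4/(5L^2)$. In this range he also proved that for each $\beta>0$ there is $\eps_\beta>0$ such that solutions starting $\eps_\beta$-close to $Q_{c_0}$ converge in $H^1(x>\beta t)$, up to translations, to a single solitary wave. At the critical speed $4/(5L^2)$ the limit may be one of the transversely modulated waves which bifurcate from $Q_{c_0}$. Pelinovsky \cite{Pe} studied the dynamics near this speed in weighted spaces. For $c_0>4/(5L^2)$, Yamazaki \cite{Y2,Y3} constructed a center stable manifold $\mathcal M_{cs}(c_0)$ of finite codimension on which $Q_{c_0}$ is orbitally stable. Asymptotic stability on this manifold was obtained for $c_0$ close to $4/(5L^2)$, see \cite[Corollary 1.4]{Y2}.

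These results leave two questions open. The first is what happens at larger speeds, in particular at the critical speeds $4k^2/(5L^2)$ with $k\ge2$. The second is what happens in the whole region $x>\beta t$ when the data are fixed and $\beta$ is small. Our main theorem answers both. We write $\tau_af(x,y)=f(x-a,y)$.

\begin{theorem}\label{main}
Let $L>0$ and $c_0>0$. There exist $\eps_0,C>0$ with the following property. Let $u$ be a solution of \eqref{ZK} such that
\[
\eps:=\sup_{t\ge0}\,\inf_{a\in\R}\norm{u(t)-\tau_aQ_{c_0}}_{H^1}\le\eps_0 .
\]
Then there exist a solitary wave profile $\Phi$ of speed $c_+$, an empty, finite or infinite sequence $c_1\ge c_2\ge\cdots>0$, and $C^1$ functions $\rho,\theta,\rho_1,\rho_2,\dots$ such that, for every $\beta>0$,
\begin{equation}\label{res}
\lim_{t\to\infty}\Bigl\lVert u(t)-\Phi(\cdot-\rho(t),\cdot-\theta(t))-\sum_{c_j\ge\beta}\tau_{\rho_j(t)}Q_{c_j}\Bigr\rVert_{H^1(x>\beta t)}=0 .
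\end{equation}
Moreover, the following holds.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item $\dot\rho\to c_+$, $\dot\theta\to0$, $\dot\rho_j\to c_j$ and $\rho_j-\rho_{j+1}\to\infty$ as $t\to\infty$.
\item $|c_+-c_0|+\norm{\Phi-Q_{c_0}}_{H^1}\le C\eps$ and $\sum_jc_j^{3/2}\le C\eps^2$.
\item Either $\Phi=Q_{c_+}$ and $\theta=0$, or $c_0=4k^2/(5L^2)$ for an integer $k\ge1$ and $\Phi$ is a modulated wave of period $2\pi L/k$ in $y$ on the branch bifurcating from $Q_{c_0}$.
\end{enumerate}
\end{theorem}

The orbital stability statements in \cite[Theorem 1.2]{Y1}, \cite[Theorem 1.1]{Y2} and \cite[Theorem 1.1]{Y3} say exactly that the data below satisfy the hypothesis of Theorem \ref{main}.

\begin{corollary}
If $c_0\le4/(5L^2)$, the conclusion of Theorem \ref{main} holds for all initial data in a neighborhood of $Q_{c_0}$ in $H^1$. If $c_0>4/(5L^2)$, it holds for all initial data in a neighborhood of $Q_{c_0}$ in $\mathcal M_{cs}(c_0)$.
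\end{corollary}

The small waves in \eqref{res} come from the following result, which needs no information on the shape of the data.

\begin{theorem}\label{small}
There is an absolute constant $\eps_*>0$ with the following property. If $u$ is a solution of \eqref{ZK} with $L\norm{u(0)}_{L^2}\le\eps_*$, then there exist an empty, finite or infinite sequence $c_1\ge c_2\ge\cdots>0$ and $C^1$ functions $\rho_j$ such that $\sum_jM(Q_{c_j})\le M(u)$, $\dot\rho_j\to c_j$, $\rho_j-\rho_{j+1}\to\infty$, and for every $\beta>0$
\[
\lim_{t\to\infty}\Bigl\lVert u(t)-\sum_{c_j\ge\beta}\tau_{\rho_j(t)}Q_{c_j}\Bigr\rVert_{H^1(x>\beta t)}=0 .
\]
\end{theorem}

\begin{remark}
By (ii), the sum in \eqref{res} is empty when $\beta>(C\eps^2)^{2/3}$. Thus convergence to a single wave holds at every speed for $\eps\lesssim\beta^{3/4}$. This exponent is optimal, as is shown by a well separated KdV two-soliton with speeds $c_0$ and $2\beta$. In particular the sum cannot be dropped.
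\end{remark}

\begin{remark}
A function of $x$ alone satisfies the hypothesis of Theorem \ref{small} when $L$ is small enough. Hence the theorem contains the resolution in $x>\beta t$ of every $H^1(\R)$ solution of the KdV equation, without any decay assumption.
\end{remark}

\begin{remark}
We do not describe the radiation, or anything else in the region $x\le o(t)$. We do not know whether two of the $c_j$ can be equal. Solutions which leave the neighborhood of an unstable line solitary wave are not covered; for these see the numerical study \cite{KSS}.
\end{remark}

We now outline the proof. As in \cite{MM1,MM2,CMPS,Y1}, monotonicity formulas produce limit solutions which decay exponentially, and Liouville type theorems identify them. Near $Q_{c_0}$ we apply the virial identity of \cite{MM2} to the exact gradient $w=S_{c(t)}'(u)$, a variant of the corrected variable of \cite{Y1}. The virial form is positive on all nonzero transverse modes, at any speed. Since we only need to show that $w=0$, neither the negative directions nor the kernel of the linearized operator play a role.

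Behind the main wave the solution is small, but it is not close to any given soliton on the scale of that soliton. Here we prove a second Liouville theorem: a small solution whose mass stays to the left of a line $x=\sigma t$, $\sigma>0$, as $t\to-\infty$ does not depend on $y$ and is a KdV multi-soliton. For the KdV part we use the Darboux and Gardner transforms, in the spirit of \cite{MV,AMV}. A related rigidity theorem for smooth non-dispersive KdV solutions, based on \cite{ES}, is due to Friederich \cite{Fr}.

To pass from limits along sequences to all times, we select a longest train of solitons that appears at the front of the solution along some sequence of times, and we show that it persists. Solitons with equal speeds cannot be excluded, so the argument of \cite{MMT} does not apply. We control them by the repulsion between neighboring solitons. For two nearly equal solitons this mechanism was analyzed in \cite{Mi,MM3,PV}.

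The paper is arranged as follows. Section 2 contains the compactness and monotonicity properties, and Section 3 two estimates for the linearized operator. In Section 4 we prove the stability of trains of small solitons. Section 5 is devoted to the Liouville theorems. Theorems \ref{main} and \ref{small} are proved in Section 6.

\section{Preliminaries}

Integrals are over $\RTL$ unless stated otherwise, and $\ip\cdot\cdot$ is the $L^2$ product. We put $J=2E+M$.

By \cite{MP}, a solution lies in $C([-T,T],H^1)\cap X^{1,\frac12+}_T$ and is unique in this class. Its norm there is bounded in terms of $T$ and $\norm{u(0)}_{H^1}$, and it depends continuously on $u(0)$. Smooth data give smooth solutions. Since $\partial_\xi(\xi^3+\xi k^2)=3\xi^2+k^2$, Plancherel's theorem in $(t,y)$ gives the local smoothing estimate for the linear flow, and hence
\begin{equation}\label{kato}
\sup_{a\in\R}\int_{-T}^T\norm{u(t)}_{H^2(|x-a|<1)}^2\,dt\le C_T\norm{u}_{X_T^{1,\frac12+}}^2 .
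\end{equation}

\begin{lemma}\label{weak}
Let $u_n,U$ be solutions with $u_n(0)\rightharpoonup U(0)$ in $H^1$. Then $u_n(t)\rightharpoonup U(t)$ in $H^1$ for every $t$, and $u_n\to U$ in $C([-T,T],L^2_{\rm loc})\cap L^2([-T,T],H^1_{\rm loc})$ for every $T$.
\end{lemma}

\begin{proof}
The sequence is bounded in $X_T^{1,\frac12+}$ and in $L^2([-T,T],H^2_{\rm loc})$, and $\partial_tu_n$ is bounded in $H^{-2}$. It is therefore precompact in the stated topologies. Every limit solves \eqref{ZK} in the uniqueness class and so equals $U$.
\end{proof}

We also use the following form of Kato's smoothing effect \cite{Ka}.

\begin{lemma}[{\cite[Proposition 2.2]{Y1}}]\label{smooth}
Let $u$ be a solution with $e^{bx}u(0)\in L^2$, $b>0$. Then $e^{bx}u\in C^\infty((0,\infty),H^\infty)$, and $\norm{e^{bx}u(1)}_{H^k}$ is bounded in terms of $k$, $b$, $\norm{u(0)}_{H^1}$ and $\norm{e^{bx}u(0)}_{L^2}$.
\end{lemma}

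The next notion will serve to remove the main wave. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$.

\begin{definition}\label{trunc}
A \emph{truncated solution} is a function $v=\chi(x-\gamma t)u$, where $\gamma>0$ and $u$ is a solution such that $\norm{u(t)}_{H^1(\gamma t/2<x<2\gamma t)}\to0$ as $t\to\infty$ and
\[
h(t):=\norm{u(t)}^2_{H^2(\gamma t<x<\gamma t+1)}\in L^1(0,\infty).
\]
\end{definition}

A truncated solution satisfies
\begin{equation}\label{forced}
v_t+\partial_x(\Delta v+v^2)=F,\qquad \norm F_{L^2}^2\le Ch,\qquad\norm F_{H^{-1}}\le C,
\end{equation}
with $F$ supported in $\gamma t\le x\le\gamma t+1$. From now on $v$ denotes either a truncated solution or a solution; in the latter case $F=h=0$.

If $t_n\to\infty$ and $x_n\in\R$, a subsequence of $v(t_n+t,x+x_n,y)$ converges in the sense of Lemma \ref{weak} to a solution of \eqref{ZK}. Indeed, in the truncated case the limit is that of $u$ if $x_n-\gamma t_n\to-\infty$, and it is zero if $x_n-\gamma t_n$ is bounded below. We call it a \emph{limit of $v$ along $(t_n,x_n)$}.

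\subsection{Monotonicity properties}

Let $R(t,x)$ be a bounded potential, smooth in $x$, and suppose that
\[
\eta_t+\partial_x\Xi=G,\qquad \Xi=\Delta\eta+2R\eta+\eta^2 .
\]
Put $e=|\nabla\eta|^2-2R\eta^2-\frac23\eta^3$. For a weight $W(t,x)$, integration by parts gives
\begin{align}
\frac d{dt}\int W\eta^2=\int\Bigl\{&W_t\eta^2-W_x\bigl(3\eta_x^2+\eta_y^2-2R\eta^2-\tfrac43\eta^3\bigr)+W_{xxx}\eta^2\notag\\
&-2WR_x\eta^2+2W\eta G\Bigr\},\label{id1}\\
\frac d{dt}\int We=\int\Bigl\{&W_te-W_x\bigl(\Xi^2+2|\nabla\eta_x|^2-4\eta_x(R\eta)_x-4\eta\eta_x^2\bigr)+W_{xxx}\eta_x^2\notag\\
&-2WR_t\eta^2-2(W\Xi+W_x\eta_x)G\Bigr\}.\label{id2}
\end{align}
We use these identities for $\eta=v-R$ and bounded weights whose derivatives decay exponentially. They are then justified by approximation with smooth solutions and \eqref{kato}. Nonlinear terms are estimated on strips $\Sigma_a=\{|x-a|<1\}$. With all norms taken on $\Sigma_a$, the inequality $\norm f_{L^4}^2\le C\norm f_{L^2}\norm f_{H^1}$ yields
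\begin{equation}\label{strip}
\begin{gathered}
\int_{\Sigma_a}|f|^3\le C\norm f_{L^2}\norm f_{H^1}^2,\qquad \int_{\Sigma_a}f^4\le C\norm f^2_{L^2}\norm f_{H^1}^2,\\
\int_{\Sigma_a}|f|f_x^2\le C\norm f_{L^2}\norm f_{H^1}\norm f_{H^2}.
\end{gathered}
\end{equation}

Let $\psi_\alpha(x)=\frac2\pi\arctan e^{\alpha x}$, so that $|\psi_\alpha''|\le\alpha\psi_\alpha'$ and $|\psi_\alpha'''|\le\alpha^2\psi_\alpha'$. Define
\[
M_z(t)=\int\psi_\alpha(x-z)v^2,\qquad J_z(t)=\int\psi_\alpha(x-z)\Bigl(|\nabla v|^2+v^2-\frac23v^3\Bigr),
\]
and $J_\infty=0$. For $\delta>0$ the \emph{active set} is
\[
\cA(t)=\{a\in\R:\norm{v(t)}_{L^2(\Sigma_a)}\ge\delta\}.
\]

\begin{lemma}\label{mono}
Let $\sigma>0$ and $0<\alpha\le\sqrt\sigma/2$. If $\delta\le\delta_0(\sigma,\alpha,L)$, the following holds.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item If $z(t)$ is Lipschitz with $\dot z\ge\sigma$, and $d(t)=\operatorname{dist}(z(t),\cA(t))$, then
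\begin{gather*}
\frac d{dt}M_{z(t)}(t)\le C(e^{-\alpha d}+h),\\
\frac d{dt}J_{z(t)}(t)+\frac1C\int\psi_\alpha'(x-z)\bigl(|\nabla^2v|^2+|\nabla v|^2+v^2\bigr)\le C(e^{-\alpha d}+h).
\end{gather*}
\item If $z_1+1\le z_2\le\infty$ and $d=\operatorname{dist}([z_1,z_2],\cA(t))$, then
\[
\norm{v(t)}_{H^1(z_1<x<z_2)}^2\le C\bigl(J_{z_1}(t)-J_{z_2}(t)\bigr)+Ce^{-\alpha d}.
\]
\end{enumerate}
The constants depend only on $\sigma,\alpha,L$, an upper bound for $\dot z$, the $H^1$ bound of $v$, and the constants in \eqref{forced}.
\end{lemma}

\begin{proof}
Use \eqref{id1} and \eqref{id2} with $R=0$, $G=F$ and $W=\psi_\alpha(x-z(t))$. The terms with $F$ are $O(h)$. We have $W_t=-\dot zW_x$, $|W_{xxx}|\le\frac\sigma4W_x$ and $\Xi^2\ge\frac12(\Delta v)^2-v^4$. So the quadratic terms are negative. They control $\int W_x(|\nabla v|^2+v^2)$ in the first inequality and the displayed integral in the second.

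For the other terms, cut the cylinder into the strips $\Sigma_a$, $a\in2\Z$, on each of which $W_x$ is comparable to a constant. If $a\notin\cA(t)$, the contribution of $\Sigma_a$ is absorbed by \eqref{strip}. If $a\in\cA(t)$, it is absorbed up to $CW_x(t,a)$, by \eqref{strip} and Young's inequality. These errors add up to at most $Ce^{-\alpha d}$, which proves (i). The same splitting gives
\[
-\partial_zJ_z\ge\frac12\int\psi_\alpha'(x-z)(|\nabla v|^2+v^2)-Ce^{-\alpha\operatorname{dist}(z,\cA(t))},
\]
and (ii) follows by integration over $[z_1,z_2]$.
\end{proof}

\begin{lemma}\label{exhaust}
Let $x_{1,n}>\dots>x_{k_0,n}>z_n$, with all consecutive differences tending to infinity. Suppose that $\tau_{-x_{k,n}}v(t_n)\rightharpoonup f_k$ in $H^1$, and that
\[
\limsup_nM_{z_n}(t_n)\le\sum_kM(f_k),\qquad\limsup_nJ_{z_n}(t_n)\le\sum_kJ(f_k).
\]
Then $r_n=v(t_n)-\sum_k\tau_{x_{k,n}}f_k$ tends to zero in $H^1(x>z_n)$.
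\end{lemma}

\begin{proof}
Let $W_n=\psi_\alpha(x-z_n)$. By weak convergence, $M_{z_n}(t_n)=\sum M(f_k)+\int W_nr_n^2+o(1)$, so $\int W_nr_n^2\to0$. As $r_n$ is bounded in $L^4$, all cubic terms containing $r_n$ tend to zero. Thus $J_{z_n}(t_n)=\sum J(f_k)+\int W_n|\nabla r_n|^2+o(1)$.
\end{proof}

\section{Linearized operator}

Let $\cL_c=-\partial_x^2+c-2Q_c$, $\LL_c=\cL_c-\partial_y^2$ and $\Lambda Q_c=\partial_cQ_c$. We recall some standard facts, see \cite{We,Y1}. The two lowest eigenvalues of $\cL_c$ are $-5c/4$ and $0$. They are simple, with eigenfunctions $Q_c^{3/2}$ and $Q_c'$, and the rest of the spectrum is positive. Moreover $\LL_c\Lambda Q_c=-Q_c$ and $M(Q_c)=12\pi Lc^{3/2}$. If $cL^2<4/5$, then
\begin{equation}\label{coer}
\ip{\LL_cf}f\ge C^{-1}\norm f_{H^1}^2-C\ip f{Q_c}^2-C\ip f{Q_c'}^2 .
\end{equation}

The first lemma holds for all $c$ and $L$. The identity in its proof is that of \cite{MM2}; see also \cite[Lemma 6.2]{Y1}.

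\begin{lemma}\label{virial}
Let $Q=Q_c$ and $\phi=-Q'/Q$. If $w\in H^3$ and $\ip w{Q^2}=0$, then
\[
-\int\phi\,w\,\LL_cw_x\ge\min\Bigl\{\frac{5c}8,\frac1{6L^2}\Bigr\}\int Qw^2 .
\]
\end{lemma}

\begin{proof}
Write $w=Qf$. We have $\cL_c(Q'f)=-2Q''f_x-Q'f_{xx}$, $(Q')^2-QQ''=Q^3/3$ and $\phi'=Q/3$. Integration by parts shows that the left side equals
\[
\frac12\int Q^3f_x^2+\frac16\int Qw_y^2=\frac12\Bigl\langle\Bigl(\cL_c+\frac{5c}4\Bigr)(Q^{1/2}w),Q^{1/2}w\Bigr\rangle+\frac16\int Qw_y^2 .
\]
Both terms are nonnegative and decouple over the Fourier modes in $y$. For the zero mode, $Q^{1/2}w$ is orthogonal to $Q^{3/2}$, and the first term gives the constant $5c/8$. For the other modes the second term gives $1/(6L^2)$.
\end{proof}

Let $\norm f_{H^s_\lambda}=\norm{e^{\lambda x}f}_{H^s}$. On the line, for $0<\lambda<\sqrt c$, let $\Pi$ be the spectral projection of $\partial_x\cL_c$ in $L^2_\lambda(\R)$ onto its generalized kernel $\operatorname{Span}\{Q_c',\Lambda Q_c\}$. We use the linear stability theorem of Pego and Weinstein \cite{PW} in the form given by Mizumachi and Tzvetkov \cite[Proposition 2.4]{MT}:
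\begin{equation}\label{PW}
\Bigl\lVert\int_0^te^{(t-s)\partial_x\cL_c}(1-\Pi)g(s)\,ds\Bigr\rVert_{L^2(\R_+,H^2_\lambda)}\le C\norm g_{L^2(\R_+,L^2_\lambda)} .
\end{equation}

\begin{lemma}\label{local}
There is an absolute constant $\kappa_*\in(0,4/5)$ with the following property. Let $cL^2\le\kappa_*$ and $\lambda=\sqrt c/100$. If $f\in C([s,T],H^1_\lambda)$ solves
\[
f_t=\partial_x\LL_cf+p_1(t)Q_c'+p_2(t)\Lambda Q_c+G
\]
with continuous $p_1,p_2$, then, with $C=C(c,L)$,
\[
\int_s^T\norm f_{H^1_\lambda}^2dt\le C\norm{f(s)}_{L^2_\lambda}^2+C\int_s^T\bigl(\norm G_{H^{-1}_\lambda}^2+\ip f{Q_c}^2+\ip f{Q_c'}^2\bigr)dt .
\]
\end{lemma}

\begin{proof}
By scaling we may take $c=1$. Let $f_1$ solve $\partial_tf_1=\partial_x(1-\Delta)f_1+G$ with $f_1(s)=f(s)$. For $Z=e^{\lambda x}f_1$,
\[
\frac12\frac d{dt}\norm Z_{L^2}^2=-\lambda\int\bigl(3Z_x^2+Z_y^2+(1-\lambda^2)Z^2\bigr)+\ip{e^{\lambda x}G}Z,
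\]
so $f_1$ obeys the required bound. The difference $f_2=f-f_1$ vanishes at time $s$ and solves the equation of $f$, with $G$ replaced by $-2\partial_x(Q_1f_1)\in L^2_tL^2_\lambda$.

For the nonzero modes of $f_2$ we use the same identity. The potential adds a term bounded by $C\norm Z_{L^2}^2\le CL^2\norm{Z_y}_{L^2}^2$ with an absolute $C$, which is absorbed if $\kappa_*$ is small. For the zero mode $\bar f_2$, the projection $1-\Pi$ removes $p_1$ and $p_2$, and \eqref{PW} bounds $(1-\Pi)\bar f_2$. Finally $\Pi\bar f_2$ is controlled by its products with $Q_1$ and $Q_1'$, because $\ip{\Lambda Q_1}{Q_1}\neq0$.
\end{proof}

\section{Orbital stability of trains of small solitons}

\begin{definition}\label{realized}
A list $(c_1,\dots,c_N)$ of positive numbers, $N\ge0$, is \emph{realized} by $v$ if there are $s_n\to\infty$ and $x_{1,n}>\dots>x_{N,n}>b_n$, with all consecutive differences tending to infinity, such that
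\[
\Bigl\lVert v(s_n)-\sum_{j=1}^N\tau_{x_{j,n}}Q_{c_j}\Bigr\rVert_{H^1(x>b_n)}\to0 .
\]
\end{definition}

The solitons are numbered from right to left, and no order of the speeds is assumed. The empty list is always realized.

In this section we fix a realized list with $c_jL^2\le\kappa_*$, numbers $0<\sigma<\sigma'<\min c_j$, and $\alpha=\sqrt\sigma/20$. Let $l_n=(x_{N,n}-b_n)/3$. If $N=0$, let $l_n=n$ and omit all terms below which refer to solitons. We draw two lines behind the train,
\[
\ell_n(t)=b_n+l_n+\sigma(t-s_n),\qquad m_n(t)=b_n+2l_n+\sigma'(t-s_n).
\]
Let $T_n\le\infty$ be the first time $t\ge s_n$ at which $\cA(t)$ meets $[\ell_n(t),m_n(t)]$.

As long as $v$ is close to a well separated train on $x>m_n(t)$, the implicit function theorem gives locally unique $C^1$ functions $\mu_j,\rho_j$ such that
\begin{equation}\label{decomp}
v=R+\eta,\quad R=\sum_jR_j,\quad R_j=\tau_{\rho_j}Q_{\mu_j},\quad\ip\eta{R_j}=\ip\eta{\partial_xR_j}=0 .
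\end{equation}
We call the gap $D_k=\rho_k-\rho_{k+1}$ \emph{ascending}, \emph{neutral} or \emph{descending} according as $c_k<c_{k+1}$, $c_k=c_{k+1}$ or $c_k>c_{k+1}$. A \emph{run} is a maximal set of consecutive indices with the same $c_j$. Put
\begin{gather*}
\norm\eta_*^2=\int\psi_\alpha(x-m_n)(|\nabla\eta|^2+\eta^2),\qquad q=\sum_{D_k\text{ neutral}}e^{-\sqrt{c_k}D_k},\\
\Theta=\norm\eta_*+\sum_j|\mu_j-c_j|+q^{1/2}.
\end{gather*}
Then $\Theta(s_n)\to0$. Let $T_n(D)$ be the smaller of $T_n$ and the first time at which an ascending gap equals $D$.

\begin{proposition}\label{train}
Let $\delta$ be small enough, depending on the list, $\sigma$, $\sigma'$ and $L$. For every small $\eps>0$ there is $D(\eps)$ with the following property. If $D\ge D(\eps)$ and $n$ is large, then \eqref{decomp} exists up to the time $T_n(D)$, and on this interval
\[
\Theta\le\eps,\qquad|\dot\rho_j-c_j|\le C\eps .
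\]
\end{proposition}

\begin{proof}
We drop the index $n$ from $s_n,\ell_n,m_n$. For a small fixed $\nu>0$ let
\[
r=\sum_{D_k\text{ not neutral}}e^{-\nu D_k}+e^{-\nu(\rho_N-m)}+e^{-\nu(m-\ell)}+e^{-\nu t},\qquad\iota=q^{9/10}+r .
\]
Suppose that $\Theta\le\eps$ and $r\le\eps^2$ on a bounded interval $[s,T]$ with $T\le T_n(D)$. We show that
\begin{equation}\label{goal}
\Theta\le C\eps^{12/11}+o(1),\qquad r=o(1)\qquad\text{on }[s,T].
\end{equation}
Here $o(1)$ denotes a quantity which tends to zero, uniformly in $T$, when first $n\to\infty$ and then $D\to\infty$. The proposition then follows by continuity. A large parameter $B$ will appear, and $\eps$ is always small depending on $B$. Constants $C$ do not depend on $B,\eps,D,n,T$, while $C_B$ may depend on $B$.

\smallskip\noindent\emph{Step 1. Modulation.}
Let $\omega_j=e^{-\sqrt{c_j}|x-\rho_j|/10}$, $\omega=\sum\omega_j$ and
\[
\cN^2=\int\omega(|\nabla\eta|^2+\eta^2)\le C\norm\eta_*^2 .
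\]
Write $\Lambda R_j=\tau_{\rho_j}\Lambda Q_{\mu_j}$, and let $\tilde R_j$ stand for $R_j$, $\Lambda R_j$ or one of their derivatives of order at most three. Then $|\tilde R_j|\le C\omega_j^{19/2}$. For distinct $i,j,l$ the triangle inequality gives
\begin{equation}\label{inter}
|\tilde R_i\tilde R_j|\le C\iota\,\omega,\qquad\int|\tilde R_i\tilde R_j\tilde R_l|\le C(\iota^2+r).
\end{equation}
If $i$ and $j$ lie in different runs, $\iota$ can be replaced by $r$ in the first bound.

For a set $K$ of indices let $R_K=\sum_{j\in K}R_j$, $I_K=R_K^2-\sum_{j\in K}R_j^2$ and
\begin{align*}
\cE_K&=\partial_tR_K+\partial_x(\partial_x^2R_K+R_K^2)\\
&=\partial_xI_K+\sum_{j\in K}\bigl(\dot\mu_j\Lambda R_j-(\dot\rho_j-\mu_j)\partial_xR_j\bigr).
\end{align*}
We omit $K$ when it contains all indices. With $\Xi$ as in Section 2,
\begin{equation}\label{eqeta}
\eta_t+\partial_x\Xi=F-\cE .
\end{equation}
In the truncated case $v\to0$ on $x>\gamma t/2$, so $\rho_1\le\gamma t/2+C$, and $\ip F{\tilde R_j}=O(r)$. Differentiating the orthogonality conditions, we obtain a linear system for $\dot\mu_j$ and $\dot\rho_j-\mu_j$ whose matrix is a small perturbation of a fixed invertible one. Therefore
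\begin{equation}\label{mod}
|\dot\mu_j|+|\dot\rho_j-\mu_j|\le C(\cN+\iota)\le C\eps .
\end{equation}
It follows that the descending gaps, $\rho_N-m$ and $m-\ell$ increase at a rate bounded below. The ascending gaps decrease at such a rate and are at least $D$. Hence
\begin{equation}\label{rsmall}
\sup_{[s,T]}r+\int_s^T(r+h)\,dt=o(1).
\end{equation}

\smallskip\noindent\emph{Step 2. A weighted energy.}
Put $B_j=B/\sqrt{c_j}$, $\alpha_j=\sqrt{c_j}/20$, and
\[
\Psi_j=\psi_{\alpha_j}(x-\rho_j-B_j)\quad(1\le j\le N),\qquad\Psi_{N+1}=\psi_\alpha(x-m).
\]
Choose $P_0>\dots>P_N>P_{N+1}=0$ and $\tilde P_0>\dots>\tilde P_N>\tilde P_{N+1}=0$ with $\tilde P_j=c_jP_j$ for $1\le j\le N$. This is possible if $P_j$ decreases fast enough. Define
\[
W=\sum_{j=1}^{N+1}(P_{j-1}-P_j)\Psi_j,\qquad\tilde W=\sum_{j=1}^{N+1}(\tilde P_{j-1}-\tilde P_j)\Psi_j,
\]
\[
\cF=\int(We+\tilde W\eta^2),\qquad\cD^2=\sum_{j=1}^{N+1}\int\partial_x\Psi_j\,\bigl(|\nabla^2\eta|^2+|\nabla\eta|^2+\eta^2\bigr).
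\]
Both weights are comparable to $\Psi_{N+1}$. Since all $D_k$ and $\rho_N-m$ exceed $C^{-1}|\log\eps|$, we have for $1\le j\le N$
\begin{equation}\label{flat}
|W-P_j|+|\tilde W-c_jP_j|+W_x+\tilde W_x\le Ce^{-B/20}\omega_j^{-1/2}.
\end{equation}
By the definition of $T_n$ and the bound on $\Theta$,
\begin{equation}\label{etasmall}
\norm\eta_{L^2(\Sigma_a)}\le\delta+C\eps\qquad\text{for all }a\ge\ell .
\end{equation}

We first claim that, for large $B$,
\begin{equation}\label{Fcoer}
\cF\ge C^{-1}\norm\eta_*^2-Cr .
\end{equation}
Take a smooth partition $\sum_{j=0}^N\chi_j^2=1$ with $|\chi_j'|\le C/B$, where for $j\ge1$ the function $\chi_j$ equals $1$ on $|x-\rho_j|\le B_j/4$ and vanishes for $|x-\rho_j|\ge B_j/2$. Up to $O(B^{-1})\norm\eta_*^2$, the quadratic part of $\cF$ is the sum of its values at $\chi_j\eta$. On the support of $\chi_0$ the potential $R$ is small. For $j\ge1$, by \eqref{flat} the form is a small perturbation of $P_j$ times the form of the translated operator $\LL_{c_j}$, and $\chi_j\eta$ almost satisfies the orthogonality conditions, so \eqref{coer} applies. The cubic term is bounded by $C(\delta+\eps)\norm\eta_*^2+Cr$, by \eqref{strip} and \eqref{etasmall}. This proves \eqref{Fcoer}.

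Next we compute $\dot\cF$ from \eqref{id1}, \eqref{id2} and \eqref{eqeta}, and sort the terms into three groups.

(a) Terms with a derivative of a weight and without the source. Each step $\Psi_j$ moves to the right with a speed at least $200$ times the square of its decay rate. As in Lemma \ref{mono}, the quadratic terms without $R$ are at most $-C^{-1}\cD^2$. By \eqref{etasmall} the cubic and quartic terms are absorbed up to $Cr$, which comes from the strips to the left of $\ell$. By \eqref{flat} the terms containing $R$ are $O(e^{-B/20}\cN^2)$.

(b) The terms
\[
-2\int(WR_t+\tilde WR_x)\eta^2=-2\sum_j\int\bigl[(\tilde W-\dot\rho_jW)\partial_xR_j+\dot\mu_jW\Lambda R_j\bigr]\eta^2 .
\]
They are $O(e^{-B/20}\cN^2)$ by \eqref{mod} and \eqref{flat}.

(c) The source term $2\ip Y{F-\cE}$, where
\[
Y=-\nabla\cdot(W\nabla\eta)+\tilde W\eta-2WR\eta-W\eta^2 .
\]
We have $|\ip YF|\le C(h+r)$, and $|\ip Y{\partial_xI}|\le C\iota\cN$ by \eqref{inter}. If $\tilde R_j$ is $\partial_xR_j$ or $\Lambda R_j$, then \eqref{inter} and \eqref{flat} give
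\[
\ip Y{\tilde R_j}=P_j\ip\eta{(-\Delta+\mu_j-2R_j)\tilde R_j}+O(e^{-B/20}\cN).
\]
The first term vanishes, since $(-\Delta+\mu_j-2R_j)\tilde R_j$ is $0$ or $-R_j$. In $\cE$ these functions come with the coefficients bounded in \eqref{mod}.

Altogether
\[
\dot\cF+C^{-1}\cD^2\le Ce^{-B/20}\cN^2+C_B(\iota^2+r+h).
\]
Since $\cF(s)=o(1)$, integration with \eqref{rsmall} and \eqref{Fcoer} gives
\begin{equation}\label{energy}
\sup_{[s,T]}\norm\eta_*^2+\int_s^T\cD^2dt\le Ce^{-B/20}\int_s^T\cN^2dt+C_B\int_s^Tq^{9/5}dt+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3. The local norm.}
Fix $j$, and let $c=c_j$, $\lambda=\sqrt c/100$, $\zeta=\chi(x-B_j)$ and $f=\zeta\,\tau_{-\rho_j}\eta$. For large $n$, $\zeta\,\tau_{-\rho_j}F=0$. By \eqref{eqeta},
\[
f_t=\partial_x\LL_cf+(\dot\rho_j-\mu_j)Q_c'-\dot\mu_j\Lambda Q_c+G,
\]
where $G$ is the sum of the following terms. We write them in the translated variable and give their bounds in $H^{-1}_\lambda$.
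\begin{itemize}
\item The commutators with $\zeta$. They live in $B_j\le x\le B_j+1$ and are bounded by $Ce^{B/100}\cD$.
\item The term $\partial_x[(\dot\rho_j-c)f-2(Q_{\mu_j}-Q_c)f-\eta f]$. It is bounded by $C\eps\norm f_{H^1_\lambda}+Cr$, where $Cr$ comes from the region behind $m$.
\item The term $-\zeta\partial_xI$, which is bounded by $C_B\iota$.
\item The potential and modulation terms of the solitons $i\ne j$, and the error made by replacing $\zeta\partial_xR_j$, $\zeta\Lambda R_j$ with $Q_c'$, $\Lambda Q_c$. By \eqref{mod} they are bounded by $Ce^{-B/20}(\cN+\iota)$.
\end{itemize}
The orthogonality conditions give $|\ip f{Q_c}|+|\ip f{Q_c'}|\le Ce^{-B/20}\cN$. Also $\norm{f(s)}_{L^2_\lambda}=o(1)$ and
\[
\int\omega_j(|\nabla\eta|^2+\eta^2)\le C\norm f_{H^1_\lambda}^2+C\cD^2 .
\]
We apply Lemma \ref{local} and sum over $j$. For large $B$ we obtain
\[
\int_s^T\cN^2dt\le Ce^{B/50}\int_s^T\cD^2dt+C_B\int_s^Tq^{9/5}dt+o(1).
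\]
Since $1/50<1/20$, we can now fix $B$ so large that this estimate and \eqref{energy} imply
\begin{equation}\label{dust}
\sup_{[s,T]}\norm\eta_*^2+\int_s^T\mathcal R\,dt\le C\int_s^Tq^{9/5}dt+o(1),\qquad\mathcal R:=\cN^2+\iota^2+r .
\end{equation}
From here on the constants may depend on this fixed $B$.

\smallskip\noindent\emph{Step 4. Repulsion.}
We differentiate $\ip\eta{R_j}=0$ and use $\ip{\Delta\eta+2R_j\eta}{\partial_xR_j}=\mu_j\ip\eta{\partial_xR_j}=0$. This gives
\begin{equation}\label{ER}
\ip\cE{R_j}=\ip{2(R-R_j)\eta+\eta^2}{\partial_xR_j}+\ip F{R_j}+\dot\mu_j\ip\eta{\Lambda R_j}=O(\mathcal R).
\end{equation}
Let $D_k$ be neutral, $K=\{j\le k\}$ and $K'=\{j>k\}$. Then $\cE=\cE_K+\cE_{K'}+2\partial_x(R_KR_{K'})$, and $\ip{\cE_{K'}}{R_K}=O(\mathcal R)$ by \eqref{inter} and \eqref{mod}. Therefore
\[
\frac12\frac d{dt}\norm{R_K}_{L^2}^2=\ip{\cE_K}{R_K}=-\int R_K^2\,\partial_xR_{K'}+O(\mathcal R).
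\]
On $x<\rho_{k+1}$ we have $R_K\le C\iota$. On $x>\rho_{k+1}$ every $\partial_xR_j$ with $j\in K'$ is negative. Keeping only $R_k$, $R_{k+1}$ and the strip $|x-\rho_k|<1$, we find
\[
\frac d{dt}\norm{R_K}_{L^2}^2\ge C^{-1}e^{-\frac{11}{10}\sqrt{c_k}D_k}-C\mathcal R .
\]
The quantity $\norm{R_K}^2_{L^2}$ varies by $O(\eps)$. We sum over $k$ and use \eqref{dust}, which gives
\[
\int_s^Tq^{11/10}dt\le C\eps+C\int_s^Tq^{9/5}dt+o(1).
\]
Since $q^{9/5}\le\eps^{7/5}q^{11/10}$, the integral on the right is absorbed, and $\int_s^Tq^{9/5}dt\le C\eps^{12/5}+o(1)$. Thus
\begin{equation}\label{dust2}
\sup_{[s,T]}\norm\eta_*^2+\int_s^T\mathcal R\,dt\le C\eps^{12/5}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 5. Speeds and neutral gaps.}
Let $K$ be a run with speed $c$. We have
\[
\frac d{dt}S_c(R_K)=\ip{S_c'(R_K)}{\cE_K},\qquad S_c'(R_K)=\sum_{j\in K}(c-\mu_j)R_j-I_K .
\]
For $j\in K$, $\ip{\cE-\cE_K}{R_j}=O(r)$. So by \eqref{inter}, \eqref{mod} and \eqref{ER} this derivative is $O(\mathcal R)$. By \eqref{dust2},
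\[
\bigl|S_c(R_K)-|K|S_c(Q_c)\bigr|\le C\eps^{12/5}+o(1).
\]
On the other hand, with all indices in $K$,
\[
S_c(R_K)=\sum_jS_c(Q_{\mu_j})+\sum_{i<j}\bigl[(c-\mu_i)\ip{R_i}{R_j}-\ip{R_i}{R_j^2}\bigr]-2\sum_{i<j<l}\int R_iR_jR_l .
\]
Since $\partial_\mu S_c(Q_\mu)=(c-\mu)\ip{Q_\mu}{\Lambda Q_\mu}$, we have $S_c(Q_\mu)\le S_c(Q_c)-C^{-1}(\mu-c)^2$ for $\mu$ near $c$. Moreover $|c-\mu_i|\ip{R_i}{R_j}\le C\eps\iota\le C\eps^{14/5}$, all $R_j$ are positive, and $\ip{R_k}{R_{k+1}^2}\ge C^{-1}e^{-\frac{11}{10}\sqrt cD_k}$. Summing over the runs, we get
\[
\sum_j(\mu_j-c_j)^2+q^{11/10}\le C\eps^{12/5}+o(1).
\]
Together with \eqref{rsmall} and \eqref{dust2} this proves \eqref{goal}. The bound on $\dot\rho_j$ is contained in \eqref{mod}.
\end{proof}

\section{Liouville property}

\subsection{Solutions near a line solitary wave}

In this subsection $c_0$ and $L$ are arbitrary, and $Q=Q_{c_0}$.

\begin{theorem}\label{liou1}
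For $b,K>0$ there is $\eps_1>0$ with the following property. Let $U$ be a solution and $\rho$ a Lipschitz function such that $V(t)=\tau_{-\rho(t)}U(t)$ satisfies, for $t\in\R$,
\[
\norm{V(t)-Q}_{H^1}+|\dot\rho(t)-c_0|\le\eps_1,\qquad\norm{e^{b|x|}V(t)}_{H^1}\le K .
\]
Then $U$ is a solitary wave.
\end{theorem}

\begin{proof}
We apply Lemma \ref{smooth} to translates of $U(t,x,y)$ and of $U(-t,-x,y)$. It follows that every spatial derivative of $V$ decays exponentially, uniformly in $t$. Put
\[
c(t)=\frac{\ip{\Delta V+V^2}{Q^2}}{\ip V{Q^2}},\qquad w=-\Delta V+c(t)V-V^2 .
\]
Then $\ip w{Q^2}=0$, and also $\ip w{V_x}=0$. We have $V_t=w_x+(\dot\rho-c)V_x$ and $(-\Delta+c-2V)V_x=w_x$. Hence
\begin{equation}\label{eqw}
w_t=\LL_{c_0}w_x+(\dot\rho-c_0)w_x-2(V-Q)w_x+\dot c\,V .
\end{equation}
Write $\norm w_Q^2=\int Qw^2$. Pairing \eqref{eqw} with $Q^2$ gives
\begin{equation}\label{cdot}
|\dot c|\le C\norm w_Q+C\eps_1\norm w_{H^1}.
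\end{equation}

We multiply \eqref{eqw} by $-(\phi+\lambda x)w$, with $\phi=-Q'/Q$ and a small $\lambda>0$. The first term is handled by Lemma \ref{virial} and by
\[
-\int xw\,\LL_{c_0}w_x=\frac12\int(3w_x^2+w_y^2+c_0w^2)-\int(xQ)'w^2,
\]
where $|\int(xQ)'w^2|\le C\norm w_Q\norm w_{L^2}$. By interpolation $\norm{(1+|x|)(V-Q)}_{L^4}\le C\eps_1^{1/2}$. So the second and third terms contribute $O(\eps_1^{1/2}\norm w_{H^1}^2)$. For the last term we use \eqref{cdot}, the bound $|\ip{xV}w|\le C\norm w_{L^2}$, and
\[
|\ip{\phi V}w|=|\ip{\phi V+V_x}w|\le C\eps_1\norm w_{L^2},
\]
which holds because $\phi Q+Q'=0$. Thus, for some $k>0$,
\begin{align*}
-\frac12\frac d{dt}\int(\phi+\lambda x)w^2\ge{}&k\norm w_Q^2+k\lambda\norm w_{H^1}^2\\
&-C\lambda\norm w_Q\norm w_{L^2}-C\eps_1^{1/2}\norm w_{H^1}^2 .
\end{align*}
Choosing first $\lambda$ and then $\eps_1$ small, we make the right side at least $\frac12k\lambda\norm w_{H^1}^2$.

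By the uniform decay, $\int(\phi+\lambda x)w^2$ is bounded, and it is $O(\norm w_{L^2})$. Hence $\norm w_{H^1}^2$ is integrable over $\R$, and the functional tends to zero along some sequences $t\to\pm\infty$. Integrating between these times we get $w\equiv0$. By \eqref{cdot}, $c$ is constant, and $U_t=-cU_x$.
\end{proof}

\begin{lemma}\label{waves}
There is $\eps_2>0$ with the following property. For given $M_+$, consider all $\Phi$ which solve \eqref{stat} for some $c$ and satisfy
\[
\norm{\Phi-Q}_{H^1}\le\eps_2,\qquad\ip\Phi{Q'}=0,\qquad M(\Phi)=M_+ .
\]
This set consists of at most one $Q_c$ and at most one circle $\{\varphi(x,y-\theta):\theta\in\R\}$. The circle can occur only if $c_0=4k^2/(5L^2)$ for an integer $k\ge1$. In that case $\varphi$ is even and $2\pi L/k$-periodic in $y$, and its component along $Q^{3/2}\cos(ky/L)$ is positive.
\end{lemma}

\begin{proof}
Pairing \eqref{stat} with $Q^2$ gives $|c-c_0|\le C\norm{\Phi-Q}_{H^1}$. By the Lyapunov--Schmidt reduction, $\Phi$ is uniquely determined by $c$ and by the component of $\Phi-Q$ in $\operatorname{Ker}\LL_{c_0}$. If this component is zero, then $\Phi=Q_c$, and the mass determines $c$.

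Otherwise $c_0=4k^2/(5L^2)$, and after a translation in $y$ the component is $aQ^{3/2}\cos(ky/L)$ with $a>0$. By uniqueness $\Phi$ is even in $x$ and $y$, and $2\pi L/k$-periodic in $y$. In this class the kernel is one-dimensional, and the eigenvalue $k^2/L^2-5c/4$ of $\LL_c$ crosses zero transversally. By the Crandall--Rabinowitz theorem \cite{CR}, the solutions other than $Q_c$ form a single curve parametrized by $a$. This is the $C^2$ curve of \cite[Proposition 1.3]{Y1} on $\R\times\T_{L/k}$. According to that proposition, the mass along it is $M(Q)+C_0a^2+o(a^2)$ with $C_0>0$. So the mass is strictly increasing for small $a>0$.
\end{proof}

\subsection{Solutions of small mass}

By a \emph{multi-soliton} we mean a solution $U$ of the KdV equation such that $-U(0)/3$ is a nonzero reflectionless Schwartz potential. Single solitons are included. By the explicit formulas \cite{GGKM,Ta}, $U$ has finitely many \emph{distinct} speeds $c_j>0$, and there are constants $x_j^\pm$ with
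\begin{equation}\label{multi}
\Bigl\lVert U(t)-\sum_j\tau_{c_jt+x_j^\pm}Q_{c_j}\Bigr\rVert_{H^1}\to0\qquad(t\to\pm\infty).
\end{equation}

\begin{theorem}\label{liou2}
There is an absolute constant $\eps_*>0$ with the following property. Let $U$ be a solution with $0<L\norm{U(0)}_{L^2}\le\eps_*$, and suppose that for some $\sigma>0$
\begin{equation}\label{tight}
\lim_{a\to\infty}\ \sup_{t\le0}\norm{U(t)}_{L^2(x>\sigma t+a)}=0 .
\end{equation}
Then $U$ does not depend on $y$, and it is a multi-soliton whose speeds are all at least $\sigma$.
\end{theorem}

\begin{proof}
Replacing $U$ by $L^2U(L^3t,Lx,Ly)$, we may assume $L=1$.

\smallskip\noindent\emph{Step 1. Decay on the right.}
We use Lemma \ref{mono} with $\sigma/2$ in place of $\sigma$. By \eqref{tight}, $\cA(t)\subset(-\infty,\sigma t+C]$ for $t\le0$. Let $t\le0$ and follow the line of slope $\sigma/2$ through $(t,\sigma t+a)$ backward in time. Along it $M_z$ tends to zero, again by \eqref{tight}. Hence
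\[
\norm{U(t)}^2_{L^2(x>\sigma t+a)}\le Ce^{-\alpha a}.
\]
Fix $0<b\le\min\{\alpha/4,1/10,\sqrt\sigma/2\}$. By Lemma \ref{smooth}, $U$ is smooth, and $e^{b(x-\sigma t)}U(t)$ is bounded in every $H^k$ for $t\le0$.

\smallskip\noindent\emph{Step 2. Independence of $y$.}
Let $\bar U$ be the mean of $U$ in $y$, and $f=U-\bar U$. For a weight $W=W(x-\sigma t)$,
\begin{align*}
\frac d{dt}\int Wf^2={}&-\int W'(3f_x^2+f_y^2+\sigma f^2)+\int W'''f^2\\
&+\frac43\int W'f^3+4\int\bar Uf(Wf)_x .
\end{align*}
We take
\[
W(x)=\bigl(e^{-(x-a_1)/10}+e^{-b(x-a_1)}\bigr)^{-1},
\]
with $a_1$ so large that $\norm{U(t)}_{L^2(x>\sigma t+a_1)}\le b\eps_*$ for $t\le0$. Direct differentiation gives $|W''|\le\frac3{10}W'$, $|W'''|\le\frac{13}{100}W'$ and $W\le W'/b$. Moreover $W\le CW'$ on $x\le a_1+2$. In this step $C$ is absolute.

By Poincar\'e's inequality in $y$, the first line is at most $-C^{-1}\int W'(|\nabla f|^2+f^2)$. On a strip $\Sigma_a$ we have
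\[
\int_{\Sigma_a}|\bar U||f|(|f|+|f_x|)\le C\norm{\bar U}_{L^2}\norm f_{L^\infty_xL^2_y}\norm f_{H^1}\le C\norm U_{L^2}\norm f_{H^1}^2 ,
\]
with norms on $\Sigma_a$. If the strip lies to the right of $\sigma t+a_1$, the factor $1/b$ in $W\le W'/b$ is compensated by the choice of $a_1$. With \eqref{strip}, the second line is therefore bounded by $C\eps_*\int W'(|\nabla f|^2+f^2)$. For small $\eps_*$ we obtain
\[
\frac d{dt}\int Wf^2\le-C^{-1}b\int Wf^2\qquad(t\le0).
\]
By Step 1 the integral is bounded for $t\le0$. So $f=0$, and $U$ solves the KdV equation.

\smallskip\noindent\emph{Step 3. The Darboux transform.}
Call $V$ \emph{tame} if it is a bounded smooth solution of $V_t-6VV_x+V_{xxx}=0$ on $(-\infty,0]\times\R$, if $|V|\le Ce^{-b(x-\sigma t)}$, and if each derivative of $V$ decays exponentially as $x\to+\infty$, locally uniformly in $t$. By Step 1, $-U/3$ is tame.

Let $V$ be tame, $\kappa>0$, and suppose that $H=-\partial_x^2+V(t)\ge-\kappa^2$ for all $t\le0$. Let $\varphi$ be the Jost solution of $H\varphi=-\kappa^2\varphi$ with $\varphi\sim e^{-\kappa x}$ at $+\infty$. It is positive by Sturm's theorem. The function $g=\kappa+\varphi_x/\varphi$ satisfies
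\[
V=g_x+g^2-2\kappa g .
\]
A solution of this Riccati equation which exists on the whole line obeys $|g-\kappa|^2\le\norm V_{L^\infty}+\kappa^2$. Thus $g$ and $g_x$ are bounded. The Volterra equation for $e^{\kappa x}\varphi$ shows that $g$ is smooth, that $|g|+|g_x|\le Ce^{-b(x-\sigma t)}$, and that all derivatives of $g$ decay exponentially at $+\infty$. Let
\[
Z=g_t+g_{xxx}-6(g^2-2\kappa g)g_x .
\]
Miura's identity reads $(\partial_x+2g-2\kappa)Z=V_t-6VV_x+V_{xxx}=0$. Hence $\varphi^2Z$ does not depend on $x$, and letting $x\to+\infty$ we get $Z=0$.

The equation $Z=0$ is invariant under $g\mapsto2\kappa-g$. By Miura's identity again,
\[
V^\flat=-g_x+g^2-2\kappa g=V-2\partial_x^2\log\varphi
\]
is a solution, and it is tame. With $A=\partial_x-\varphi_x/\varphi$ we have $H+\kappa^2=A^*A$ and $-\partial_x^2+V^\flat+\kappa^2=AA^*$. The kernel of $A^*$ is trivial, because $1/\varphi\notin L^2$. So if $-\kappa^2$ is an isolated eigenvalue of $H$, the passage to $V^\flat$ removes it and leaves the rest of the spectrum unchanged.

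\smallskip\noindent\emph{Step 4. Conclusion.}
The negative spectrum of $-\partial_x^2-U(t)/3$ is discrete. It does not depend on $t$: this is classical for Schwartz solutions, and follows for $U$ by approximation in $H^1$. We remove the eigenvalues below $-\sigma/12$ one at a time, starting from the lowest. After finitely many steps we reach a tame $V$ with $H\ge-\kappa^2$, where now $\kappa^2=\sigma/12$. For the corresponding $g$ and $W=e^{b(x-\sigma t)}$, the equation $Z=0$ gives
\begin{align*}
\frac d{dt}\int_\R Wg^2&=b\int_\R W\bigl((b^2-\sigma)g^2-3g_x^2-3g^4+8\kappa g^3\bigr)\\
&\le b\Bigl(b^2-\sigma+\frac{16}3\kappa^2\Bigr)\int_\R Wg^2\le-\frac{b\sigma}4\int_\R Wg^2 .
\end{align*}
The integral is bounded for $t\le0$. Hence $g=0$ and $V=0$.

Reading the transforms backward, we see that $-U(0)/3$ arises from the zero potential by adding finitely many bound states. Each addition is $V=V^\flat-2\partial_x^2\log(1/\varphi)$, where $1/\varphi$ is a positive solution for $V^\flat$ that is unbounded at both ends. This operation maps reflectionless Schwartz potentials to reflectionless Schwartz potentials \cite{DT}. So $U$ is a multi-soliton. Finally, \eqref{multi} for $t\to-\infty$ and \eqref{tight} force $c_j\ge\sigma$.
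\end{proof}

We decrease $\eps_*$ so that $\eps_*^2\le12\pi\kappa_*^{3/2}$. Then $L^2M(Q_c)\le\eps_*^2$ implies $cL^2\le\kappa_*$.

\section{Asymptotic stability}

\subsection{Resolution for small mass}

\begin{lemma}\label{separate}
Let $t_n\to\infty$ and $x_{1,n}>\dots>x_{k_0,n}>b_n$, with all consecutive differences tending to infinity. Suppose that
\[
\Bigl\lVert v(t_n)-\sum_k\tau_{x_{k,n}}U_k(0)\Bigr\rVert_{H^1(x>b_n)}\to0
\]
for multi-solitons $U_k$. Write down the speeds of $U_1$ in decreasing order, then those of $U_2$, and so on. The resulting list is realized.
\end{lemma}

\begin{proof}
Fix $T>0$, and let $z_n(t)=\frac12(b_n+x_{k_0,n})+t-t_n$. The limit of $v$ along $(t_n,z_n(t_n))$ is zero. So the distance from $z_n(t)$ to $\cA(t)$ tends to infinity, uniformly on $[t_n,t_n+T]$. By Lemma \ref{mono}, at time $t_n+T$ we have $M_{z_n}\le\sum M(U_k)+o(1)$ and $J_{z_n}\le\sum J(U_k)+o(1)$. The limit of $v$ along $(t_n,x_{k,n})$ is $U_k$. Lemma \ref{exhaust} now gives
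\[
\Bigl\lVert v(t_n+T)-\sum_k\tau_{x_{k,n}}U_k(T)\Bigr\rVert_{H^1(x>z_n(t_n+T))}\to0 .
\]
We let $T\to\infty$, use \eqref{multi}, and take a diagonal sequence.
\end{proof}

The next proposition contains Theorem \ref{small}.

\begin{proposition}\label{resolve}
Let $v$ be a solution or a truncated solution with $\limsup_{t\to\infty}L\norm{v(t)}_{L^2}\le\eps_*$. Then the conclusion of Theorem \ref{small} holds for $v$, with $\sum_jM(Q_{c_j})\le\limsup_{t\to\infty}M(v(t))$.
\end{proposition}

\begin{proof}
Every realized list satisfies $\sum M(Q_{c_j})\le\limsup M(v(t))$, and so $c_jL^2\le\kappa_*$. Let $N(\sigma)$ be the largest length of a realized list with all entries at least $\sigma$. It is a finite, integer valued and nonincreasing function of $\sigma>0$. Given $\beta>0$, we can therefore choose
\[
0<\sigma<\sigma'<\sigma''<\beta\qquad\text{with}\qquad N(\sigma)=N(\sigma'')=:N .
\]
Among the realized lists of length $N$ with entries at least $\sigma''$, we take one with the least number of \emph{inversions}, that is, of pairs $i<j$ with $c_i<c_j$. We use the notation of Section 4 for this list. We take $\delta$ so small that both Proposition \ref{train} and Lemma \ref{mono}, with $\sigma/2$ in place of $\sigma$, apply. Up to the time $T_n(D)$, with $D$ large, every active point lies either to the left of $\ell_n$ or within a bounded distance of some $\rho_j$.

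\smallskip\noindent\emph{Step 1. There is no collision.}
We claim that for every large $D$ we have $T_n(D)=T_n$ for all large $n$. Otherwise $t_n:=T_n(D)<T_n$ along a subsequence. Ascending gaps decrease at a rate bounded above and below. Hence $t_n-s_n\to\infty$, and for each $D'>D$ we have $T_n(D')\ge t_n-CD'$ for large $n$. By Proposition \ref{train},
\begin{equation}\label{past}
\lim_{t\to-\infty}\ \limsup_{n\to\infty}\Theta(t_n+t)=0 .
\end{equation}

We may assume that each gap $D_k(t_n)$ has a finite or infinite limit. The infinite ones, which include all descending gaps, divide the indices into groups. At least one group has two or more elements. For a group $K$, pick $i\in K$ and let $U_K$ be a limit of $v$ along $(t_n,\rho_i(t_n))$. After a further extraction, $\rho_j(t_n+t)-\rho_i(t_n)\to\tilde\rho_j(t)$ for $j\in K$ and $t\le0$. These functions have slope at least $\sigma$. By \eqref{past} their mutual distances tend to infinity as $t\to-\infty$, and
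\[
\Bigl\lVert U_K(t)-\sum_{j\in K}\tau_{\tilde\rho_j(t)}Q_{c_j}\Bigr\rVert_{H^1}\to0\qquad(t\to-\infty).
\]
In particular $U_K$ satisfies \eqref{tight}, and it is a multi-soliton by Theorem \ref{liou2}. Comparison with \eqref{multi} shows that its speeds are the $c_j$, $j\in K$, and that they increase strictly with $j$.

Lemma \ref{mono} along $m_n$ gives
\[
M_{m_n(t_n)}(t_n)\le\sum_jM(Q_{c_j})+o(1)=\sum_KM(U_K)+o(1),
\]
and the same for $J$. By Lemmas \ref{exhaust} and \ref{separate}, the list obtained by reversing each group is realized. It has fewer inversions, a contradiction.

It follows from the claim that, as $n\to\infty$, we have $\Theta\to0$, $\dot\rho_j\to c_j$ and $D_k\to\infty$, uniformly on $[s_n,T_n)$.

\smallskip\noindent\emph{Step 2. No new wave arrives.}
We claim that $T_n=\infty$ for large $n$. Suppose that $T_n<\infty$ along a subsequence. Then there is an active point $a_n\in[\ell_n(T_n),m_n(T_n)]$. We have $T_n-s_n\to\infty$, since otherwise the limit of $v$ along $(s_n,a_n)$ would vanish at time zero but not identically.

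We show that, uniformly for $t\in[s_n,T_n]$ and $a\ge1$,
\begin{equation}\label{wedge}
\norm{v(t)-R(t)}^2_{H^1(x>\ell_n(t)+a)}\le Ce^{-\alpha a}+o(1).
\end{equation}
On $x>m_n(t)-1$ this follows from Step 1. So let $t<T_n$ and $\ell_n(t)+a\le m_n(t)-1$, and consider the curve
\[
z(t')=\min\Bigl\{\ell_n(t)+a-\frac\sigma2(t-t'),\ m_n(t')\Bigr\},\qquad s_n\le t'\le t .
\]
Its distance to $\cA(t')$ is at least the minimum of $a+\frac\sigma2(t-t')$, $m_n(t')-\ell_n(t')$ and $\rho_N(t')-m_n(t')-C$. Lemma \ref{mono} (i) gives
\[
J_{\ell_n(t)+a}(t)\le J_{z(s_n)}(s_n)+Ce^{-\alpha a}+o(1).
\]
Both $J_{z(s_n)}(s_n)$ and $J_{m_n(t)}(t)$ are equal to $\sum J(Q_{c_j})+o(1)$. Now Lemma \ref{mono} (ii) on the interval $[\ell_n(t)+a,m_n(t)]$ proves \eqref{wedge}. The case $t=T_n$ follows by continuity.

Let $U$ be a limit of $v$ along $(T_n,\ell_n(T_n))$. By \eqref{wedge}, $a_n-\ell_n(T_n)$ is bounded, so $U\neq0$. Also by \eqref{wedge}, $U$ satisfies \eqref{tight}. By Theorem \ref{liou2} it is a multi-soliton with speeds at least $\sigma$. By Lemma \ref{weak} there is $t_*<0$ at which the convergence to $U(t_*)$ is strong in $H^1_{\rm loc}$ along a subsequence. Together with \eqref{wedge} this gives
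\[
\bigl\lVert v(T_n+t_*)-R(T_n+t_*)-\tau_{\ell_n(T_n)}U(t_*)\bigr\rVert_{H^1(x>\ell_n(T_n)-a)}\to0
\]
for every fixed $a$, and hence also when $a$ tends to infinity slowly enough with $n$. By Lemma \ref{separate}, a list of length greater than $N$ with entries at least $\sigma$ is realized. This contradicts $N(\sigma)=N$.

\smallskip\noindent\emph{Step 3. Conclusion.}
We now know that $T_n(D)=\infty$ for large $n$. An ascending gap would reach $D$ in finite time, so $c_1\ge\dots\ge c_N$. For two large values of $n$, the two decompositions \eqref{decomp} describe the same train on a common half line when $t$ is large. By local uniqueness their parameters then coincide. So we have one family $\rho_j(t)$, to which Step 1 applies with every large $n$. Since $m_n(t)<\beta t$ for large $t$, we conclude that as $t\to\infty$
\[
\Bigl\lVert v(t)-\sum_{j=1}^N\tau_{\rho_j(t)}Q_{c_j}\Bigr\rVert_{H^1(x>\beta t)}\to0,\qquad\dot\rho_j\to c_j,\qquad\rho_j-\rho_{j+1}\to\infty .
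\]
If we repeat the construction with a smaller $\beta'$, this convergence shows that the entries larger than $\beta$ are the same, and that their positions agree up to $o(1)$. Letting $\beta\to0$ we obtain one sequence $(c_j,\rho_j)$. For a given $\beta$ we use the list constructed for $\beta/2$, and note that a soliton with $c_j<\beta$ tends to zero in $H^1(x>\beta t)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $Q=Q_{c_0}$. In this subsection the constants depend only on $c_0$ and $L$. The implicit function theorem gives $\rho\in C^1$ such that $V(t)=\tau_{-\rho(t)}u(t)$ satisfies $\ip V{Q'}=0$ and $\norm{V-Q}_{H^1}\le C\eps$. Differentiating the orthogonality condition, we find
\begin{equation}\label{rhodot}
\dot\rho=\frac{\ip{\Delta V+V^2}{Q''}}{\ip V{Q''}}=c_0+O(\eps).
\end{equation}
We apply Lemma \ref{mono} to $u$ with $\sigma=c_0/16$. If $\eps_0$ is small, $\cA(t)$ lies within a bounded distance of $\rho(t)$.

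\smallskip\noindent\emph{Step 1. Localization.}
Along a line $z=\gamma t+b$ with $\sigma\le\gamma\le c_0/2$, the error in Lemma \ref{mono} (i) is integrable in time. So $M_z$ and $J_z$ converge as $t\to\infty$, and
\begin{equation}\label{flux}
\int_0^\infty\!\int\psi_\alpha'(x-\gamma t-b)\bigl(|\nabla^2u|^2+|\nabla u|^2+u^2\bigr)\,dt<\infty .
\end{equation}
By \eqref{flux}, the limits do not depend on $b$. Let $a>0$. Following the line of slope $\sigma$ through $(t,\rho(t)-a)$ forward in time, we get
\[
\lim_{t'\to\infty}J_{\sigma t'}(t')\le J_{\rho(t)-a}(t)+Ce^{-\alpha a}.
\]
Following the line of slope $\sigma$ through $(t,\rho(t)+a)$ back to time zero, we get
\[
J_{\rho(t)+a}(t)\le J_{\rho(t)+a-\sigma t}(0)+Ce^{-\alpha a},
\]
and the first term on the right tends to zero as $t\to\infty$. Lemma \ref{mono} (ii) now yields
\begin{equation}\label{loc}
\limsup_{t\to\infty}\norm{u(t)}^2_{H^1(x>\sigma t,\ |x-\rho(t)|>a)}\le Ce^{-\alpha a}.
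\end{equation}

\smallskip\noindent\emph{Step 2. The main wave.}
Let $t_n\to\infty$, and let $U$ be a limit of $u$ along $(t_n,\rho(t_n))$. After extraction, $\rho(t_n+\cdot)-\rho(t_n)$ converges to a Lipschitz function. By \eqref{rhodot} and \eqref{loc}, Theorem \ref{liou1} applies with $b$ and $K$ independent of $\eps$. So $\Phi=U(0)$ is a solitary wave profile. Its distance to $Q$ and the distance of its speed to $c_0$ are $O(\eps)$.

Let $M_+$ and $J_+$ be the limits of $M_{2\sigma t}(t)$ and $J_{2\sigma t}(t)$. By \eqref{loc} and Lemma \ref{weak}, $M(\Phi)=M_+$. For almost every $t$, the convergence to $U(t)$ is strong in $H^1_{\rm loc}$ along a subsequence, so that also $J(\Phi)=J(U(t))=J_+$. By Lemma \ref{exhaust},
\begin{equation}\label{strong}
\norm{u(t_n)-\tau_{\rho(t_n)}\Phi}_{H^1(x>2\sigma t_n)}\to0 .
\end{equation}

The curve $V(t)$ is continuous and precompact in $L^2_{\rm loc}$, so its set of limit points as $t\to\infty$ is connected. It is contained in the set described in Lemma \ref{waves}. Hence it is either a single point $Q_{c_+}$ or a subset of the circle $\{\varphi(x,y-\theta)\}$. In both cases all limit points have the same speed $c_+$. The quotient in \eqref{rhodot} is weakly continuous in $V$ and equals $c_+$ at these points, so $\dot\rho\to c_+$.

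In the first case we put $\Phi=Q_{c_+}$ and $\theta=0$. In the second we put $\Phi=\varphi$ and
\[
\zeta(t)=\int V(t)\,Q^{3/2}e^{iky/L}.
\]
Then $|\zeta|$ has a positive limit. By the equation for $V$, $\dot\zeta$ is a weakly continuous function of $V$ which vanishes at the limit points, so $\dot\zeta\to0$. We define $\theta\in C^1$ for large $t$ by $\zeta=|\zeta|e^{ik\theta/L}$; thus $\dot\theta\to0$. Since \eqref{strong} holds along a subsequence of every sequence of times, in both cases
\begin{equation}\label{mainwave}
\norm{u(t)-\Phi(\cdot-\rho(t),\cdot-\theta(t))}_{H^1(x>2\sigma t)}\to0\qquad(t\to\infty).
\end{equation}

\smallskip\noindent\emph{Step 3. The small waves.}
Let $\gamma=4\sigma=c_0/4$ and $v=\chi(x-\gamma t)u$. By \eqref{flux} and \eqref{mainwave}, $v$ is a truncated solution, and
\[
\norm{u(t)-v(t)-\Phi(\cdot-\rho(t),\cdot-\theta(t))}_{H^1(\RTL)}\to0 .
\]
Moreover $\limsup_{t\to\infty}\norm{v(t)}_{L^2}\le C\eps$. If $\eps_0$ is small, Proposition \ref{resolve} applies to $v$. It gives \eqref{res}, the asymptotics of the $\rho_j$, and $12\pi L\sum_jc_j^{3/2}\le C\eps^2$. This proves Theorem \ref{main}. \qed

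\begin{thebibliography}{99}

\bibitem{AMV} M. A. Alejo, C. Mu\~noz and L. Vega, \emph{The Gardner equation and the $L^2$-stability of the $N$-soliton solution of the Korteweg--de Vries equation}, Trans. Amer. Math. Soc. \textbf{365} (2013), 195--212.

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons}, Arch. Ration. Mech. Anal. \textbf{220} (2016), 639--710.

\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. \textbf{8} (1971), 321--340.

\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. \textbf{32} (1979), 121--251.

\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. \textbf{5} (1983), 97--116.

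\bibitem{Fr} X. Friederich, \emph{Non dispersive solutions of the generalized KdV equations are typically multi-solitons}, arXiv:2007.01577.

\bibitem{GGKM} C. S. Gardner, J. M. Greene, M. D. Kruskal and R. M. Miura, \emph{Korteweg--de Vries equation and generalizations. VI. Methods for exact solution}, Comm. Pure Appl. Math. \textbf{27} (1974), 97--133.

\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. \textbf{8}, Academic Press, 1983, 93--128.

\bibitem{KSS} C. Klein, J.-C. Saut and N. Stoilov, \emph{Numerical study of the transverse stability of line solitons of the Zakharov--Kuznetsov equations}, arXiv:2204.11646.

\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, \emph{The Cauchy problem for the Euler--Poisson system and derivation of the Zakharov--Kuznetsov equation}, Progr. Nonlinear Differential Equations Appl. \textbf{84}, Birkh\"auser, 2013, 181--213.

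\bibitem{MM1} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 219--254.

\bibitem{MM2} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. \textbf{341} (2008), 391--427.

\bibitem{MM3} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. \textbf{183} (2011), 563--648.

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. \textbf{231} (2002), 347--373.

\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003), 735--753.

\bibitem{Mi} T. Mizumachi, \emph{Weak interaction between solitary waves of the generalized KdV equations}, SIAM J. Math. Anal. \textbf{35} (2003), 1042--1080.

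\bibitem{MT} T. Mizumachi and N. Tzvetkov, \emph{$L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method}, arXiv:1403.5321.

\bibitem{MP} L. Molinet and D. Pilod, \emph{Bilinear Strichartz estimates for the Zakharov--Kuznetsov equation and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 347--371.

\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. \textbf{164} (1994), 305--349.

\bibitem{Pe} D. Pelinovsky, \emph{Normal form for transverse instability of the line soliton with a nearly critical speed of propagation}, arXiv:1706.00064.

\bibitem{PV} D. Pilod and F. Valet, \emph{Dynamics of the collision of two nearly equal solitary waves for the Zakharov--Kuznetsov equation}, arXiv:2403.02262.

\bibitem{Ta} S. Tanaka, \emph{On the $N$-tuple wave solutions of the Korteweg--de Vries equation}, Publ. Res. Inst. Math. Sci. \textbf{8} (1972/73), 419--427.

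\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.

\bibitem{Y1} Y. Yamazaki, \emph{Stability for line solitary waves of Zakharov--Kuznetsov equation}, J. Differential Equations \textbf{262} (2017), 4336--4389. Statement numbers refer to the arXiv version.

\bibitem{Y2} Y. Yamazaki, \emph{Center stable manifolds around line solitary waves of the Zakharov--Kuznetsov equation}, J. Dynam. Differential Equations \textbf{36} (2024), 871--914. Statement numbers refer to arXiv:1808.07315.

\bibitem{Y3} Y. Yamazaki, \emph{Center stable manifolds around line solitary waves of the Zakharov--Kuznetsov equation with critical speed}, arXiv:2004.10088.

\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, \emph{On three dimensional solitons}, Sov. Phys. JETP \textbf{39} (1974), 285--286.

\end{thebibliography}
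\end{document}
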